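\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\swapnumbers
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}

\def\AA{\mathbb{A}}
\def\FF{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\calA{\mathcal{A}}
\def\calB{\mathcal{B}}
\def\calC{\mathcal{C}}
\def\calH{\mathcal{H}}
\def\calL{\mathcal{L}}
\def\calM{\mathcal{M}}
\def\calO{\mathcal{O}}
\def\calP{\mathcal{P}}
\def\calX{\mathcal{X}}
\def\bR{\mathbf{R}}
\def\frc{\mathfrak{c}}
\def\frt{\mathfrak{t}}
\newcommand{\Ql}{\mathbb{Q}_\ell}
\newcommand{\Sym}{\textup{Sym}}
\newcommand{\Hilb}{\textup{Hilb}}
\newcommand{\IC}{\textup{IC}}
\newcommand{\Gr}{\textup{Gr}}
\newcommand{\GL}{\textup{GL}}
\newcommand{\Hom}{\textup{Hom}}
\newcommand{\Spec}{\textup{Spec}\,}
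\newcommand{\Frob}{\textup{Frob}}
\newcommand{\Tr}{\textup{Tr}}
\newcommand{\SO}{\textup{SO}}
\newcommand{\st}{\textup{st}}
\newcommand{\cJac}{\overline{\textup{Jac}}}
\newcommand{\pH}{{}^{p}\textup{H}}
\newcommand{\pD}{{}^{p}D}
\newcommand{\cohog}[2]{\textup{H}^{#1}({#2})}

\title{Macdonald formula for curves with arbitrary singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Maulik--Yun and Migliorini--Shende extended Macdonald's formula to integral curves with planar singularities. We prove the formula for every smoothing of an integral curve, with no restriction on the singularities, the family or the characteristic. The Hilbert scheme is replaced by the intersection complex of the relative symmetric product, which it computes in the planar case. We also find the correct formula for reducible curves. For varieties of any dimension with isolated singularities, we determine exactly when the formula holds for all Schur functors. Applied to cameral curves, these results give a Macdonald formula for the Hitchin fibers of every semisimple group, and zeta functions with a functional equation whose special values are its stable orbital integrals.
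\end{abstract}

\maketitle

\section{Introduction}
Fix an algebraically closed field $k$ and a prime $\ell$ invertible in $k$. For a smooth connected projective curve $C$, Macdonald \cite{Mac} computed the cohomology of the symmetric products:
\begin{equation}\label{Mac}
\cohog{*}{\Sym^n(C)}\cong\bigoplus_{i+j\leq n,\ i,j\geq0}\bigwedge^i\cohog{1}{C}[-i-2j](-j).
\end{equation}
Maulik and Yun \cite{MY} and Migliorini and Shende \cite{MS} extended this to integral curves with planar singularities. In their formula $\Sym^n(C)$ becomes the Hilbert scheme $\Hilb^n(C)$, and $\bigwedge^i\cohog{1}{C}[-i]$ becomes the graded piece $\Gr^P_i\cohog{*}{\cJac(C)}$ of the perverse filtration on the cohomology of the compactified Jacobian. In \cite{MY} the characteristic is zero or exceeds the multiplicities of $C$. Rennemo \cite{Ren} found another proof. Migliorini, Shende and Viviani \cite{MSV} treated reduced planar curves, and Felisetti \cite{Fe} treated nested Hilbert schemes. Maulik and Toda \cite{MT} and Zhao \cite{Zh} proved versions for stable pairs on local surfaces, with vanishing cycles as coefficients; Zhao's version allows non-reduced curves.

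All of this work rests on the geometry of curves on a smooth surface. For a non-planar curve, $\cJac(C)$ is reducible \cite{Rego}, and even the numerical consequences of the formula can fail. For example, glue three rational points of $\PP^1_{\FF_q}$ so that the branches become the coordinate axes in $\AA^3$. The arithmetic genus is $2$, but a count of ideals gives
\[
(1-t)(1-qt)\sum_n\#\Hilb^n(C)(\FF_q)t^n=1-2t+(q^2+q+1)t^2+(q^2-2q)t^3,
\]
whereas in the planar case one gets a polynomial of degree $4$ with a functional equation.

In this paper we remove the planarity hypothesis by changing the object. A {\em smoothing} of $C$ is a flat projective family $\pi:\calC\to\calB$ over a normal irreducible variety, with smooth geometrically connected generic fiber, together with a point $b\in\calB(k)$ such that $C=\calC_b$. Let $V$ be the local system $\bR^1\pi_*\Ql$ on the locus of smooth fibers. We normalize intersection complexes to begin in degree zero, and put
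\[
\cohog{*}{\Sym^n(C),\IC}:=\cohog{*}{\Sym^n(C),\IC_{\Sym^n(\calC/\calB)}},\qquad J_i:=\IC_{\calB}(\textstyle\bigwedge^iV)_b[-i].
\]
We regard $J_i$ as a graded vector space. By the decomposition theorem, $\bigoplus_iJ_i$ is a summand of the cohomology of the fiber over $b$ of any nonsingular projective model of the Jacobian fibration.

\begin{theorem}\label{th:main}
Let $C$ be a reduced projective curve over $k$, with any smoothing. If $C$ is irreducible, then for every $n\geq0$ there is an isomorphism of graded vector spaces
\begin{equation}\label{main}
\cohog{*}{\Sym^n(C),\IC}\cong\bigoplus_{i+j\leq n,\ i,j\geq0}J_i[-2j](-j).
\end{equation}
If $C$ is reducible, then \eqref{main} fails for all large $n$.
\end{theorem}

If $C$ is a local complete intersection, we may use its versal deformation, and both sides become invariants of $C$. If $C$ is moreover planar and integral, then
\[
\cohog{*}{\Sym^n(C),\IC}=\cohog{*}{\Hilb^n(C)},\qquad J_i=\Gr^P_i\cohog{*}{\cJac(C)}.
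\]
Thus Theorem \ref{th:main} contains the main theorem of \cite{MY}, in every characteristic (Corollary \ref{c:planar}). For non-planar curves we claim neither equality. In general both sides of \eqref{main} depend on the smoothing, and we say nothing about curves which have none.

For reducible curves the formula has to be read in a derived sense. After replacing $\calB$ by an \'etale neighborhood of $b$, choose disjoint divisors $\Delta,\Delta'\subset\calC$. Each should be a disjoint union of sections through the smooth locus of $\pi$, meeting every component of every fiber. The cohomology of a smooth fiber $\calC_s$ is computed by the complex of local systems
\begin{equation}\label{cell}
V^\bullet=\left[\cohog{0}{\Delta_s}\to\cohog{1}{\calC_s-\Delta'_s,\Delta_s}\to\cohog{0}{\Delta'_s}(-1)\right]
\end{equation}
in degrees $0,1,2$. Write $d_\calB=\dim\calB$, and let $\pi_n:\Sym^n(\calC/\calB)\to\calB$ be the projection.

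\begin{theorem}\label{th:red}
For any smoothing of a reduced curve, $\pH^{i+d_\calB}\bR\pi_{n,*}\IC$ is the $i$-th cohomology of the complex of perverse sheaves obtained by applying $\IC_\calB(-)[d_\calB]$ to each term of $\Sym^n(V^\bullet)$.
\end{theorem}

The additional supports found in \cite{MSV} thus measure the failure of the middle extension to be exact. Theorem \ref{th:cell} gives a less explicit formula of the same kind, in which the fibers may be non-reduced and of any dimension. For isolated singularities we can say exactly when no correction is needed.

\begin{theorem}\label{th:dim}
Let $f:\calX\to\calB$ be a flat projective morphism to a normal irreducible variety. Assume that the generic fiber is smooth and geometrically connected of dimension $d\geq1$, and that every fiber has finitely many non-smooth points. Let $\calH=\bigoplus_i\bR^if_*\Ql[-i]$ on the locus of smooth fibers, and let $f_n:\calX^n\to\calB$ be the $n$-th fiber power. The following are equivalent.
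\begin{enumerate}
\item The Betti number $\dim\cohog{d+1}{\calX_b}$ does not depend on $b\in\calB(k)$.
\item For all $n$, we have $\bR f_{n,*}\IC_{\calX^n}\cong\bigoplus_i\IC_\calB((\calH^{\otimes n})^i)[-i]$.
\end{enumerate}
In this case the same formula holds for each Schur functor. In particular, the direct image of $\IC_{\Sym^n(\calX/\calB)}$ is $\bigoplus_i\IC_\calB((\Sym^n\calH)^i)[-i]$.
\end{theorem}

One reason to allow non-planar curves is that spectral curves, which govern the Hitchin fibration for $\GL_r$, give way to cameral curves for other groups. Let $G$ be semisimple, let $\rho$ be the reflection representation of its Weyl group, and let $\calM\to\calA$ be its Hitchin fibration on a curve $X$. A general $a\in\calA$ defines a local system $\rho_a$ on an open subset of $X$. Let $E_n$ be the intersection complex on $\Sym^n(X)\times\calA$ whose stalk at a general point $(D,a)$ is $\bigotimes_{x\in D}\rho_{a,x}$.

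\begin{theorem}\label{th:G}
Let $a$ be an anisotropic point of the Hitchin base. Under the assumptions of \S\ref{ss:cam}, the stable part of the cohomology of the Hitchin fiber satisfies
\[
\Gr^P_n\cohog{*}{\calM_a}_{\st}\cong\cohog{*}{\Sym^n(X)\times\{a\},E_n}\qquad\text{for all }n\geq0.
\]
\end{theorem}

The local form of this result is Theorem \ref{th:local}. Over local function fields, it extends to split semisimple groups Yun's theorem \cite{Yun} relating orbital integrals for $\GL_r$ to zeta functions of orders.

\subsection{Idea of the proof}
Our starting point is the observation in \cite[Lemma 2.9, Corollary 2.10]{MY} that the relative Hilbert--Chow map of a good planar family is small. The support theorem of \cite{MY} is therefore a statement about the intersection complex of the symmetric product, and this statement makes sense for any family. We prove it by passing to the fiber power and integrating out one factor at a time. At each step the intersection complex differs from a pullback only on a locus finite over the base. This locus is too small to create a new support (Lemma \ref{l:step}). Neither Jacobians nor Ng\^o's support theorem enter the proofs of Theorems \ref{th:main}--\ref{th:dim}.

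The converse statements come from comparing degrees in large Schur functors. Theorem \ref{th:red} uses Beilinson's device of imposing opposite support conditions along two ample divisors \cite[Lemma 3.3]{Be}. For $n=1$ and a smooth total space, the relation between supports and the cohomology of the fibers was studied in \cite{BFNP} and \cite{Br}. Traces on intersection complexes were used as Dirichlet coefficients by Diaconu and Pa\c{s}ol \cite{DP} and by Sawin \cite{Sa}.

\section{Macdonald formula for families}

\subsection{Assumptions on the family}\label{ss:assumption}
By a {\em family} we mean a flat projective morphism $f:\calX\to\calB$ to an irreducible variety, whose generic fiber is smooth and geometrically connected of dimension $d\geq1$. Let $j:\calB_0\hookrightarrow\calB$ be a smooth dense open subset over which $f$ is smooth, and let $\iota:Z\hookrightarrow\calB$ be its complement. We use the same letters for base changes of $j$ and $\iota$. Let $\calH^i=\bR^if_*\Ql|_{\calB_0}$ and $\calH=\bigoplus\calH^i[-i]$. Symmetric groups act on tensor powers with the Koszul sign rule.

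By flatness, the fiber power $\calX^n$ is irreducible. Put
\[
K_n=\bR f_{n,*}\IC_{\calX^n}.
\]
The map $\calX^n\to\Sym^n(\calX/\calB)$ is a finite quotient, so the direct image of $\IC_{\Sym^n(\calX/\calB)}$ on $\calB$ is $K_n^{S_n}$. By the decomposition theorem \cite[6.2.5]{BBD}, every summand of $K_n$ is the sum of its shifted perverse cohomology sheaves.

Recall that a perverse sheaf $M$ equals $j_{!*}j^*M$ if and only if it has no nonzero subobject or quotient supported on $Z$. Equivalently, $\iota^*M\in\pD^{\leq-1}$ and $\iota^!M\in\pD^{\geq1}$ \cite[1.4.24, 1.4.25]{BBD}.

For the application to cameral curves we allow a finite group $\Gamma$ to act on $\calX$ over $\calB$. We fix a self-dual representation $\rho$ of $\Gamma$ and write $K_\rho=(K\otimes\rho)^\Gamma$. In Theorems \ref{th:main}--\ref{th:dim} both $\Gamma$ and $\rho$ are trivial. Consider two conditions, both stable under base change:
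\begin{enumerate}
\item[(A1)] The non-smooth locus $\Sigma\subset\calX$ of $f$ is finite over $\calB$.
\item[(A2)] The sheaf $(\bR^if_*\Ql)_\rho$ is lisse on $\calB$ for every $i>d$.
\end{enumerate}

\begin{lemma}\label{l:sp}
Assume (A1), and let $\overline\eta$ be a geometric generic point of $\calB$. The specialization map $\cohog{i}{\calX_b}\to\cohog{i}{\calX_{\overline\eta}}$ is bijective for $i\geq d+2$ and surjective for $i=d+1$. If $\calB$ is normal, then (A2) holds if and only if $\dim\cohog{d+1}{\calX_b}_\rho$ is independent of $b$.
\end{lemma}
\begin{proof}
Pull back to a trait joining $\overline\eta$ to $b$. The vanishing cycles are supported on the finite set $\Sigma_b$, and they lie in degrees at most $d$ by \cite[I, 4.2]{SGA7}. This gives the first assertion. The second follows, since a constructible sheaf on a normal variety is lisse when all its specialization maps to $\overline\eta$ are bijective.
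\end{proof}

\subsection{Integrating out one factor}
The next lemma is the key step. It is essential that it assumes nothing about the singularities of the base.

\begin{lemma}\label{l:step}
Assume (A1) and (A2), and let $\calL$ be a local system on $\calB_0$. Then for every $i$,
\[
\pH^{i+d_\calB}\left(\bR f_*\IC_\calX(f^*\calL)\right)_\rho\cong\IC_\calB(\calL\otimes\calH^i_\rho)[d_\calB].
\]
\end{lemma}
\begin{proof}
Let $F=\IC_\calB(\calL)[d_\calB]$ and $M=\IC_\calX(f^*\calL)[d_\calB+d]$, and put $K=(\bR f_*M)_\rho$. The formula is clear on $\calB_0$. We must show that each $\pH^mK$ is a middle extension.

Smooth pullback commutes with middle extension, so $M=f^*F[d]$ on $\calX-\Sigma$. Let $\sigma:\Sigma\hookrightarrow\calX$. Since $\Sigma$ is finite over $\calB$ and $d\geq1$, we have $\sigma^*f^*F[d]\in\pD^{\leq-1}$. We also have $\sigma^*M\in\pD^{\leq-1}$ and $\sigma^!M\in\pD^{\geq1}$. Hence
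\[
\Hom(\sigma^*f^*F[d],\sigma^!M[m])=0\qquad\text{for }m=0,1.
\]
The identity on $\calX-\Sigma$ therefore extends to a unique map $f^*F[d]\to M$, which is $\Gamma$-equivariant. Its cone is supported on $\Sigma$ and lies in $\pD^{\leq-1}$. Finite direct images are $t$-exact. Writing $R=(\bR f_*\Ql)_\rho$, we obtain a triangle
\begin{equation}\label{tri}
F\otimes R[d]\to K\to Q\to,\qquad Q\in\pD^{\leq-1}.
\end{equation}

Now truncate $R$ for the ordinary $t$-structure, and put
\[
A=F\otimes(\tau_{\leq d}R)[d],\qquad A'=F\otimes(\tau_{>d}R)[d].
\]
Tensoring with a complex in ordinary degrees $\leq0$ preserves the support conditions which define $\pD^{\leq m}$. Thus $A\in\pD^{\leq0}$ and $\iota^*A\in\pD^{\leq-1}$. It follows that $\pH^0A$ has no nonzero quotient supported on $Z$. By (A2), we have $A'\in\pD^{\geq1}$, and for $m\geq1$ the perverse sheaf $\pH^mA'=F\otimes(\bR^{d+m}f_*\Ql)_\rho$ is a middle extension.

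Combining the triangle $A\to F\otimes R[d]\to A'\to$ with \eqref{tri}, we find that $\pH^mK\cong\pH^mA'$ for $m\geq1$, and that $\pH^0K$ is a quotient of $\pH^0A$. So $\pH^mK$ is a middle extension for $m\geq1$, and $\pH^0K$ has no nonzero quotient supported on $Z$.

Up to a Tate twist, the Verdier dual of $K$ is the complex attached in the same way to $\calL^\vee$. Hence $\pH^mK$ is also a middle extension for $m\leq-1$, and $\pH^0K$ has no nonzero subobject supported on $Z$.
\end{proof}

\begin{prop}\label{p:supp}
Assume (A1) and (A2). For all $n$ and $i$ there is a canonical $S_n$-equivariant isomorphism
\[
\pH^{i+d_\calB}(K_n\otimes\rho^{\boxtimes n})^{\Gamma^n}\cong\IC_\calB\left((\calH_\rho^{\otimes n})^i\right)[d_\calB].
\]
\end{prop}
\begin{proof}
We prove the following by induction on $n$. For each semisimple local system $\calL$ on $\calB_0$, every simple perverse constituent of
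\[
\left(\bR f_{n,*}\IC_{\calX^n}(f_n^*\calL)\otimes\rho^{\boxtimes n}\right)^{\Gamma^n}
\]
has support $\calB$. This is clear for $n=0$.

The projection $p:\calX^n\to\calX^{n-1}$ is a base change of $f$, so it satisfies (A1) and (A2). By Lemma \ref{l:step}, the perverse cohomology sheaves of $(\bR p_*\IC_{\calX^n}(f_n^*\calL))_\rho$ are shifts of
\[
\IC_{\calX^{n-1}}\left(f_{n-1}^*(\calL\otimes\calH^i_\rho)\right).
\]
This identification is $\Gamma^{n-1}$-equivariant, because it is so over $\calB_0$. The local system $\calH^i$ is semisimple \cite[3.4.13]{WeilII}. Since the coefficients have characteristic zero, so is $\calL\otimes\calH^i_\rho$. The induction hypothesis and the perverse Leray spectral sequence for $f_n=f_{n-1}\circ p$ complete the step.

Now take $\calL=\Ql$. A perverse sheaf whose constituents all have support $\calB$ is the middle extension of its restriction to $\calB_0$. That restriction is given by the K\"unneth formula.
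\end{proof}

\subsection{Necessity of the condition}
For the rest of this section $\Gamma$ and $\rho$ are trivial. For $b\in\calB(k)$, let
\[
\Pi_b=\Ql\cdot1\oplus\bigoplus_{i>d}\cohog{i}{\calX_b}\subset\cohog{*}{\calX_b}.
\]

\begin{lemma}\label{l:inj}
Assume (A1). The natural map $\Ql\to\IC_{\calX^n}$ induces an $S_n$-equivariant injection $\Pi_b^{\otimes n}\hookrightarrow\cohog{*}{K_{n,b}}$.
\end{lemma}
\begin{proof}
By spreading out \cite[\S6.1]{BBD}, we may assume that the data are defined over a finite field. Choose a smooth ample divisor $Y\subset\calX_b$ disjoint from $\Sigma_b$. Its complement is affine, so the Gysin map $\cohog{i-2}{Y}(-1)\to\cohog{i}{\calX_b}$ is surjective for $i>d$. Hence the part of $\Pi_b^{\otimes n}\subset\cohog{*}{\calX_b^n}$ in degree $m$ is pure of weight $m$.

Let $N$ be the cone of $\Ql\to\IC_{\calX^n}$. This map is injective on cohomology sheaves, so those of $N$ are quotients of those of $\IC_{\calX^n}$. Therefore $N$ has weights $\leq0$ \cite[5.3.2]{BBD}. The kernel of $\cohog{m}{\calX_b^n}\to\cohog{m}{K_{n,b}}$ is a quotient of $\cohog{m-1}{\calX_b^n,N}$. As $\calX_b^n$ is proper, this group has weights at most $m-1$.
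\end{proof}

\begin{prop}\label{p:conv}
Assume (A1). If $K_n\cong\bigoplus_i\IC_\calB((\calH^{\otimes n})^i)[-i]$ for all $n$, then $\dim\cohog{d+1}{\calX_b}$ is independent of $b$.
\end{prop}
\begin{proof}
Suppose not. By Lemma \ref{l:sp}, some $\calX_b$ has more cohomology than $H=\cohog{*}{\calX_{\overline\eta}}$ in degree $d+1$, and the same amount in each higher degree. Let $U\subset\Pi_b$ be the part in degrees $d+1,d+3,\dots$. Let $r=\dim U$, and let $s$ be the sum of the degrees in a homogeneous basis of $U$.

Fix a homogeneous basis of $H$. Call a basis vector {\em matching} if its degree has the parity of $d+1$. The degrees of any set of at most $r$ matching vectors add up to at most $s-2$.

For $m\geq1$, let $\lambda$ be the partition $(m^r)$ of $n=mr$ if $d$ is odd, and its transpose if $d$ is even. Let $S^\lambda$ be the corresponding Schur functor on graded vector spaces. Then $S^\lambda U\cong(\det U)^{\otimes m}$ is a line in degree $ms$. By Lemma \ref{l:inj}, the $\lambda$-isotypic part of $K_n$ has a nonzero stalk in degree $ms$.

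On the other hand, $S^\lambda H$ has a homogeneous basis indexed by the hook tableaux of shape $\lambda$, filled with basis vectors of $H$ \cite{BR}. In such a tableau no even vector is repeated in a column, and no odd vector is repeated in a row. So each matching vector occurs at most $m$ times, and each other vector at most $r$ times. Since there are $mr$ boxes, $S^\lambda H$ lies in degrees at most $m(s-2)+2dr\dim H$.

By hypothesis, the perverse cohomology sheaves of $K_n$ are middle extensions, and hence so are their $\lambda$-isotypic parts. The stalks of an intersection complex on $\calB$ lie in degrees at most $d_\calB$. We conclude that
\[
ms\leq m(s-2)+2dr\dim H+d_\calB,
\]
which is false for large $m$.
\end{proof}

\subsection{Arbitrary families}\label{ss:cell}
We now drop (A1) and (A2). We give two constructions of a smooth connected variety $T$ and a bounded complex $P^\bullet$ of objects of $D^b_c(\calX\times T)$.

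(a) Let $d=1$, and suppose we are given $\Delta,\Delta'$ as in \eqref{cell}. Let $T$ be a point, and let $u,u'$ be the inclusions of the complements of $\Delta,\Delta'$. The boundary and residue maps give a complex in degrees $0,1,2$,
\[
P^\bullet=\left[\mathbb{Q}_{\ell,\Delta}[-1]\to u_!\Ql\otimes\bR u'_*\Ql\to\mathbb{Q}_{\ell,\Delta'}[-1](-1)\right].
\]

(b) Let $f$ be any family with $\calX\subset\PP^N\times\calB$, and let $T=\GL_{N+1}\times\GL_{N+1}$. For nonempty $I\subset\{0,\dots,N\}$, let $u_I$ be the inclusion of the set of $(x,g,g')\in\calX\times T$ such that the coordinates of $gx$ indexed by $I$ are nonzero. Define $u'_I$ in the same way using $g'x$. Let $P^\bullet$ be the tensor product of the two \v{C}ech complexes, graded by
\[
P^a=\bigoplus_{d+|I'|-|I|=a}u_{I,!}\Ql\otimes\bR u'_{I',*}\Ql.
\]

Both constructions have the following properties.
\begin{enumerate}
\item[(P1)] \'Etale locally, $\calX\times T$ is isomorphic over $\calB$ to a product $Y\times T'$, with $Y$ a $\calB$-scheme and $T'$ a smooth variety, in such a way that $P^\bullet$ is pulled back from $T'$. After shifting its terms by $\dim T'$, the complex on $T'$ is a complex of perverse sheaves. Its only cohomology is the constant perverse sheaf, in degree $d$.
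\item[(P2)] Each $P^a$ is a direct sum of objects, each of which is both the $!$-extension of its restriction to an open set $U$ and the $*$-extension of its restriction to an open set $U'$. The sets $U,U'$ are affine over $\calB\times T$, and in the charts of (P1) they are pulled back from $T'$.
\end{enumerate}

To check these in case (a), take $T'=\AA^1$ near $\Delta\cup\Delta'$ and $T'=\Spec k$ elsewhere. Then (P1) follows from the two exact sequences of perverse sheaves on $\AA^1$,
\[
0\to\delta_0\to u_!\Ql[1]\to\Ql[1]\to0,\qquad 0\to\Ql[1]\to\bR u_*\Ql[1]\to\delta_0(-1)\to0.
\]
Each of $U,U'$ is the complement of one of the ample divisors $\Delta,\Delta'$.

In case (b), write $x=h(x)e_0$ locally on $\calX$, with $h(x)\in\GL_{N+1}$ and $e_0\in\PP^N$ a fixed point. The substitution $(g,g')\mapsto(gh(x),g'h(x))$ gives a chart with $T'=T$. In this chart $P^\bullet$ is the external product of the two \v{C}ech resolutions of $\Ql$ attached to an affine open cover of $\GL_{N+1}$. For (P2), take the sources of $u_I$ and $u'_{I'}$.

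In both cases put $V^a=\bR f_*P^a[d]$ on $\calB_0\times T$. In case (a) this gives the complex \eqref{cell}. External products below are taken over $\calB$.

\begin{theorem}\label{th:cell}
In either case, let $e=\dim(\calB\times T^n)$. The terms of $(V^\bullet)^{\boxtimes n}$ become perverse after a shift by $e$, and there are $S_n$-equivariant isomorphisms
\[
\pH^{i+e}(K_n\boxtimes\mathbb{Q}_{\ell,T^n})\cong\textup{H}^i\left(j_{!*}\left((V^\bullet)^{\boxtimes n}[e]\right)\right).
\]
Here $[e]$ and $j_{!*}$ are applied termwise, and $\textup{H}^i$ is taken in the abelian category of perverse sheaves on $\calB\times T^n$.
\end{theorem}

Pullback to $\calB\times T^n$ is fully faithful on perverse sheaves. So the theorem determines $\pH^*K_n$ with its $S_n$-action, and hence determines $K_n^{S_n}$.

\begin{proof}
Let $M$ be the perverse intersection complex of $\calX^n\times T^n$, and let $p$ be the projection to $\calB\times T^n$. Put $M^\bullet=M\otimes(P^\bullet)^{\boxtimes n}$. By (P1), $M^\bullet$ is \'etale locally the external product over $k$ of the perverse intersection complex of $Y_1\times_\calB\dots\times_\calB Y_n$ with a complex of perverse sheaves on $\prod T'_i$. It follows that each term of $M^\bullet$ is perverse, with
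\begin{equation}\label{strict}
\iota^*M^a\in\pD^{\leq-1},\qquad\iota^!M^a\in\pD^{\geq1}.
\end{equation}
It also follows that the only cohomology of $M^\bullet$ lies in degree $nd$ and is locally isomorphic to $M$. On a dense open set $P^\bullet$ is a constant complex, so this cohomology is $M$.

Let $N$ be one of the summands of $M^a$ provided by (P2). By the same local description, $N$ and $\iota^*N$ are $*$-extensions from $U'_1\times_\calB\dots\times_\calB U'_n$, while $N$ and $\iota^!N$ are $!$-extensions from $U_1\times_\calB\dots\times_\calB U_n$. Both open sets are affine over $\calB\times T^n$. For an affine morphism, the $*$-direct image is right $t$-exact and the $!$-direct image is left $t$-exact \cite[4.1.1, 4.1.2]{BBD}. Since $p$ is proper, $\bR p_*N$ is perverse. Moreover, \eqref{strict} gives
\[
\iota^*\bR p_*N=\bR p_*\iota^*N\in\pD^{\leq-1},\qquad\iota^!\bR p_*N=\bR p_*\iota^!N\in\pD^{\geq1}.
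\]
Thus $\bR p_*M^a$ is the middle extension of its restriction to $\calB_0\times T^n$. By the K\"unneth formula, this restriction is the term of $(V^\bullet)^{\boxtimes n}$ in degree $a$, shifted by $e$.

The spectral sequence of the stupid filtration on $M^\bullet$ has a single nonzero row, and gives
\[
\pH^{i-nd}\bR p_*M\cong\textup{H}^i(\bR p_*M^\bullet).
\]
Since $\bR p_*M=K_n\boxtimes\mathbb{Q}_{\ell,T^n}[e+nd]$, this is the formula. The identification $\textup{H}^{nd}(M^\bullet)\cong M$ twists the action of $S_n$ by $\textup{sgn}^d$. So does moving the $n$ shifts by $d$ across the K\"unneth isomorphism. The two twists cancel.
\end{proof}

\section{Applications}

\subsection{Proofs of Theorems \ref{th:main}, \ref{th:red} and \ref{th:dim}}\label{ss:proof}
Theorem \ref{th:dim} follows from Lemma \ref{l:sp} and Propositions \ref{p:supp} and \ref{p:conv}. Theorem \ref{th:red} follows by taking $S_n$-invariants in case (a) of Theorem \ref{th:cell}.

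Let $C$ be integral. After shrinking $\calB$, all fibers of $\pi$ are geometrically integral, so (A1) and (A2) hold. Take $S_n$-invariants in Proposition \ref{p:supp} and expand $\Sym^n\calH$ as in \eqref{Mac}. This gives
\begin{equation}\label{pervmac}
\bR\pi_{n,*}\IC\cong\bigoplus_{i+j\leq n,\ i,j\geq0}\IC_\calB({\textstyle\bigwedge^iV})[-i-2j](-j),
\end{equation}
and the induced isomorphisms of perverse cohomology sheaves are canonical. The stalk at $b$ is \eqref{main}.

Suppose instead that $C$ has $r\geq2$ components. Then $\Pi_b$ has dimension $r+1$ and lies in even degrees. By Lemma \ref{l:inj}, the left side of \eqref{main} has dimension at least $\binom{n+r}{r}$. The right side has dimension at most $(n+1)\sum_i\dim J_i$. So \eqref{main} fails for large $n$. \qed

\smallskip
Reducedness cannot be dropped from Theorem \ref{th:main}. In characteristic zero, take general binary forms $u,v$ of degrees $m\geq1$ and $2m$. The family of double covers $y^2=s^2u^2+s^3v$ of $\PP^1$ has an irreducible fiber at $s=0$. Its normalization is the family $y^2=u^2+sv$, whose special fiber is reducible, and the two sides of \eqref{main} do not change under this finite birational map.

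\subsection{Versal deformations}
The versal deformation of a connected reduced local complete intersection curve is a smoothing with smooth base.

\begin{prop}\label{p:versal}
Let $C$ be such a curve, and let $\calC\to\calB$ be versal at $b$.
\begin{enumerate}
\item The spaces $J_i$ and the complexes $\IC|_{\Sym^n(C)}$ do not depend on the versal family. The stalk of the latter at $\sum n_pp$ is a tensor product over $p$ of graded vector spaces depending only on $n_p$ and $\widehat\calO_{C,p}$.
\item If $C$ is planar, then $\Hilb^n(\calC/\calB)\to\Sym^n(\calC/\calB)$ is a small resolution over a neighborhood of $b$. Hence $\cohog{*}{\Sym^n(C),\IC}=\cohog{*}{\Hilb^n(C)}$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Two versal families have a common smooth pullback, which gives the independence. Let $\calC_p\to\calB_p$ be an algebraic miniversal deformation of the singular point $p$. As in \cite[\S3.4]{MY}, after an \'etale base change there is a smooth map $\calB\to\prod_p\calB_p$ such that $\calC$ is, \'etale locally at each $p$, the pullback of $\calC_p$. So $\Sym^n(\calC/\calB)$ is, \'etale locally at $\sum n_pp$, smooth over $\prod_p\Sym^{n_p}(\calC_p/\calB_p)$. This gives the tensor product decomposition.

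(2) The Hilbert--Chow map decomposes in the same way. It therefore suffices to treat one versal deformation of each planar singularity. We take for $\calB$ the space of nonzero polynomials on $\AA^2$ of degree at most $N$, with $N\geq2n$ large. Every subscheme of length at most $2n$ imposes independent conditions on these polynomials. Thus the relative Hilbert scheme is open in a vector bundle over $\Hilb^n(\AA^2)$. It is smooth and irreducible of dimension $d_\calB+n$, and birational to the relative symmetric product.

The punctual Hilbert scheme of length $m$ has dimension $m-1$ \cite{Ia}. Hence the pairs $(Y,Y')$ in $\Hilb^n(\AA^2)$ with the same cycle form a set of dimension at most $2n$. If $Y\neq Y'$, then containing both imposes at least $n+1$ conditions on a curve. So the fiber square of the relative Hilbert--Chow map has dimension at most $d_\calB+n-1$ away from the diagonal. This says that the map is small.
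\end{proof}

\begin{cor}\label{c:planar}
Let $C$ be an integral projective curve with planar singularities, in any characteristic. For its versal deformation we have $J_i=\Gr^P_i\cohog{*}{\cJac(C)}$, and
\[
\cohog{*}{\Hilb^n(C)}\cong\bigoplus_{i+j\leq n,\ i,j\geq0}\Gr^P_i\cohog{*}{\cJac(C)}[-2j](-j).
\]
\end{cor}
\begin{proof}
We may assume that $\pi$ has a section through its smooth locus. For large $m$, $\Hilb^m(\calC/\calB)$ is a projective bundle over the relative compactified Jacobian \cite[Theorem 8.4]{AK}. So near $b$, the direct image of $\Ql$ from the latter is a summand of $\bR\pi_{m,*}\IC$. By \eqref{pervmac}, its perverse cohomology sheaves are middle extensions. They are therefore the $\IC_\calB(\bigwedge^iV)[d_\calB]$. Now apply Theorem \ref{th:main} and Proposition \ref{p:versal}.
\end{proof}

\subsection{Functional equation}\label{ss:fe}
Let $C$ be geometrically integral of arithmetic genus $g_a$ over $\FF_q$, with a smoothing over a smooth base, also defined over $\FF_q$. Traces on complexes are alternating traces of the geometric Frobenius. Put
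\[
Z(t,C)=\sum_{n\geq0}t^n\sum_{D\in\Sym^n(C)(\FF_q)}\Tr(\Frob,\IC_D).
\]
The canonical isomorphisms in \eqref{pervmac} commute with Frobenius, so
\[
Z(t,C)=\frac{P(t)}{(1-t)(1-qt)},\qquad P(t)=\sum_{i=0}^{2g_a}\Tr(\Frob,J_i)t^i.
\]
The symplectic form on $V$ gives isomorphisms $\bigwedge^{g_a-i}V\cong(\bigwedge^{g_a+i}V)(i)$, which extend to the intersection complexes. Since $J_0=\Ql$, the polynomial $P$ has degree $2g_a$, and
\[
Z(t,C)=(qt^2)^{g_a-1}Z(q^{-1}t^{-1},C).
\]
Thus the rationality and functional equation of \cite[Theorem 1.2]{MY} hold for $Z(t,C)$, even when $C$ is not Gorenstein.

\subsection{Cameral curves}\label{ss:cam}
Let $G$ be semisimple, with Cartan subalgebra $\frt$, Weyl group $W$ and Coxeter number $h$. Put $\frc=\frt/W$, and let $\rho$ be the reflection representation of $W$ over $\Ql$. Assume that $k=\mathbb{C}$, or that $k=\overline\FF_p$ with $p>2h$. Let $X$ be a smooth connected projective curve of genus $g_X$, and $L$ a line bundle on $X$ of even degree greater than $2g_X$.

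The Hitchin base is $\calA=\cohog{0}{X,\frc_L}$, and the cameral curve of $a\in\calA$ is $\widetilde X_a=X\times_{\frc_L}\frt_L$. This curve is reduced if $a$ is generically regular semisimple, and it is smooth and connected for general $a$ \cite[\S\S4.5--4.7]{NgoFL}. The group $W$ permutes its components transitively; let $W_a$ be the stabilizer of one of them. A generically regular semisimple $a$ is {\em anisotropic} if $\rho^{W_a}=0$.

Let $\calB$ be the largest open subset of the anisotropic locus on which the stratum with $\delta$-invariant $\delta$ has codimension at least $\delta$, for every $\delta$. In characteristic zero this is the whole anisotropic locus \cite{NgoDe}. In Theorem \ref{th:G} we assume $a\in\calB$.

Let $V$ now denote the local system with fiber $\cohog{1}{\widetilde X_a}_\rho$ at a general point $a$, and let $\varphi:\calM\to\calA$ be the Hitchin map. Ng\^o's support theorem (\cite[\S7.8]{NgoFL}, \cite{NgoDe}) states that over $\calB$,
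\begin{equation}\label{Ngo}
(\pH^{n+d_\calB}\bR\varphi_*\Ql)_{\st}\cong\IC_\calB({\textstyle\bigwedge^nV})[d_\calB].
\end{equation}
The subscript denotes invariants under the component groups of the Picard stack acting on $\calM$.

\subsection{Proof of Theorem \ref{th:G}}
Let $\calX\to\calB$ be the family of cameral curves, and take $\Gamma=W$. The fibers are reduced, so (A1) holds. Since $\cohog{2}{\widetilde X_a}_\rho=\rho^{W_a}(-1)=0$, so does (A2). We have $\calH_\rho=V[-1]$.

The map $\nu_n:\calX^n\to\Sym^n(X)\times\calB$ is the quotient by $W^n\rtimes S_n$. Hence
\begin{equation}\label{En}
E_n=(\nu_{n,*}\IC_{\calX^n}\otimes\rho^{\boxtimes n})^{W^n\rtimes S_n}.
\end{equation}
By Proposition \ref{p:supp}, the direct image of $E_n$ on $\calB$ is $\IC_\calB(\bigwedge^nV)[-n]$. Compare this with \eqref{Ngo} and take the stalk at $a$. \qed

\subsection{A local Macdonald formula}\label{ss:local}
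Let $G$ be split semisimple over $\FF_q$, of characteristic $p>2h$. Put $\calO=\FF_q[[x]]$, with fraction field $F$. Let $a\in\frc(\calO)$ be regular semisimple over $F$. It determines a torus $T_a$ over $F$ and a Galois action on $\rho$. Let $\rho^I$ be the inertia invariants, and let $\delta$ be the dimension of the affine Springer fiber of $a$. Let $\SO_a$ be the stable orbital integral of the characteristic function of $\mathfrak{g}(\calO)$. We normalize measures so that $G(\calO)$ and the parahoric subgroup of $T_a(F)$ have volume one.

Consider the affine space of pairs $(D,\alpha)$, where $D\in\Sym^n(\AA^1)$ and $\alpha:D\to\frc$ is a morphism. On a dense open subset it carries the local system with fiber $\bigotimes_{y\in D}\rho_{\alpha(y)}$, where $\rho$ is viewed as a local system on the regular semisimple locus of $\frc$. Let $c_n(a)$ be the trace of Frobenius on the stalk of its intersection complex at $(n\cdot0,\ a\bmod x^n)$. By construction, $c_n(a)$ depends only on $a$ modulo $x^n$.

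\begin{theorem}\label{th:local}
We have
\[
\sum_{n\geq0}c_n(a)t^n=\frac{P_a(t)}{\det(1-t\,\Frob\,|\,\rho^I)},
\]
where $P_a$ is a polynomial of degree $2\delta$ such that
\[
P_a(t)=(qt^2)^\delta P_a(q^{-1}t^{-1}),\qquad P_a(1)=\SO_a.
\]
\end{theorem}
\begin{proof}
Define the power series $P_a$ by the first formula. We use three facts from \cite{NgoFL}.
\begin{enumerate}
\item[(i)] For large $M$, and over any finite extension of $\FF_q$, changing $a$ modulo $x^M$ changes neither the $W$-cover $\Spec\calO\times_\frc\frt$ nor the affine Springer fiber with its symmetries, up to isomorphism (\S3.5).
\item[(ii)] For $X=\PP^1$ and $\deg L$ large, a general $a'\in\calA$ with $a'\equiv a\bmod x^M$ lies in $\calB$ and is transversal to the discriminant away from $0$ (\S8.6). In particular $\widetilde X_{a'}$ is smooth away from $0$.
\item[(iii)] The value of $\SO_a$ over $\FF_{q^m}$ is the trace of $\Frob^m$ on a fixed virtual representation (\S\S8.1, 8.2).
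\end{enumerate}
The coefficients of $P_a$ also have the property in (iii). An identity between such traces which holds for all large $m$ holds for $m=1$. We may therefore assume that the point $a'$ in (ii) is defined over $\FF_q$. We take $M$ larger than the valuation of the discriminant of $a$, and $\deg L\geq M$.

{\em Step 1: the Euler product.} The germ $\Spec\calO\times_\frc\frt$ is a complete intersection, so its $W$-equivariant deformations are unobstructed. The first-order ones form a quotient of $\frc(\calO/x^M)$, since they are killed by the discriminant. Hence a linear space of polynomial maps $\AA^1\to\frc$ which surjects onto $\frc(\calO/x^M)$ gives an equivariantly versal deformation, at each of its points congruent to $a$.

For two such deformations, the completed semilocal rings of the $n$-th fiber powers over $0$ are $W^n\rtimes S_n$-equivariantly isomorphic, after adjoining formal variables. Stalks of intersection complexes depend only on these rings, by smooth base change and Popescu's theorem. One such deformation is $\calA$. Another is the space of polynomials of very large degree, whose product with $\Sym^n(\AA^1)$ is smooth over the space of pairs $(D,\alpha)$. By \eqref{En}, it follows that $c_n(a)$ is the trace on the stalk of $E_n$ at $(n\cdot0,a')$.

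The family of cameral curves is smooth at the points of $\widetilde X_{a'}$ not lying over $0$. So the stalk of $E_n$ at $(\sum n_vv,a')$ is the tensor product of the stalk of $E_{n_0}$ at $(n_0\cdot0,a')$ with the spaces $\Sym^{n_v}(\rho^{I_v})$ for $v\neq0$. Let $V^\flat$ be the $\rho$-part of $\textup{H}^1$ of the normalization of $\widetilde X_{a'}$. Since $a'$ is anisotropic, the Artin $L$-function of $\rho_{a'}$ is $\det(1-t\,\Frob\,|\,V^\flat)$. The trace formula and the proof of Theorem \ref{th:G} now give
\begin{equation}\label{euler}
\det(1-t\,\Frob\,|\,V^\flat)\,P_a(t)=\sum_n\Tr\left(\Frob,\IC_\calB({\textstyle\bigwedge^nV})_{a'}\right)(-t)^n.
\end{equation}

{\em Step 2: the functional equation.} The map $\cohog{1}{\widetilde X_{a'}}_\rho\to V^\flat$ is surjective, with kernel of weight $0$. It thus has a unique Frobenius-equivariant section. Over the henselization of $\calB$ at $a'$, this section gives a map from the geometrically constant local system $V^\flat$ to $V$. The map respects the symplectic forms defined by the cup product and an invariant symmetric form on $\rho$. These forms are nondegenerate, so $V=V^\flat\oplus V'$ there, with $V'$ symplectic.

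Half the rank of $V$ is the dimension of the Picard stack at $a'$, and half the dimension of $V^\flat$ is that of its abelian part. So $V'$ has rank $2\delta$ \cite[\S4.9]{NgoFL}. Cancelling the factor $V^\flat$ in \eqref{euler} gives
\[
P_a(t)=\sum_{n=0}^{2\delta}\Tr\left(\Frob,\IC({\textstyle\bigwedge^nV'})_{a'}\right)(-t)^n.
\]
The degree and the functional equation follow as in \S\ref{ss:fe}.

{\em Step 3: the special value.} By \eqref{Ngo}, the right side of \eqref{euler} at $t=1$ is the trace of Frobenius on $\cohog{*}{\calM_{a'}}_{\st}$. Let $\mathcal{J}^0$ be the fiberwise neutral component of the regular centralizer of $a'$. Let $\calP^0$ be the neutral component of the stack of $\mathcal{J}^0$-torsors on $X$. Ng\^o's product formula \cite[\S\S8.2, 8.4]{NgoFL} gives
\[
\Tr(\Frob,\cohog{*}{\calM_{a'}}_{\st})=\#\calP^0(\FF_q)\cdot\textup{vol}(\mathcal{J}^0(\calO))\cdot\SO_a,
\]
because the factors away from $0$ equal $1$ by transversality.

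Up to isogeny, $\calP^0$ is an extension of an abelian variety with first cohomology $V^\flat$ by the quotient of the parahoric subgroup of $T_a$ by $\mathcal{J}^0(\calO)$ \cite[\S4.8]{NgoFL}. By Lang's theorem, this quotient has $\textup{vol}(\mathcal{J}^0(\calO))^{-1}$ rational points. Hence the trace equals $\det(1-\Frob\,|\,V^\flat)\cdot\SO_a$. The determinant is nonzero, so \eqref{euler} gives $P_a(1)=\SO_a$.
\end{proof}

\end{document}
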